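\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
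\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\title{Fourier Coefficients of Residual Eisenstein Series and the Realization of Special Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every special unipotent orbit of a split reductive group over a number field is attached to a unitary automorphic representation. The main step concerns the square-integrable residue of the spherical Borel Eisenstein series defined by a distinguished orbit of the dual group. We show that the orbit attached to it is the Barbasch--Vogan dual, in all Cartan types. The proof rests on a local-global principle: a maximal Fourier coefficient with a large enough split stabilizer determines the associated variety of the archimedean components.
\end{abstract}

\maketitle

\section{Introduction}

The size of an automorphic representation is measured by the unipotent orbits for which it has nonzero Fourier coefficients. This article shows that all special orbits arise in this way, for every split reductive group, and exhibits the representations.

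Let $F$ be a number field with adele ring $\A$, and let $G$ be a connected reductive group over $F$. We identify unipotent orbits with nilpotent orbits in the Lie algebra $\fg$ over $\overline F$. A nilpotent element $f\in\fg(F)$ determines a unipotent subgroup $U_2$ and a character $\psi_f$ of $U_2(F)\bs U_2(\A)$, hence a Fourier coefficient
\begin{equation}\label{eq:intro}
\int\limits_{U_2(F)\bs U_2(\A)}\varphi(ug)\,\overline{\psi_f(u)}\,du .
\end{equation}
Following Ginzburg \cite{Gin}, an orbit $\OO$ is \emph{attached} to an automorphic representation $\pi$ if \eqref{eq:intro} is nonzero on $\pi$ for some $f\in\OO$ and vanishes on $\pi$ for all $f\notin\overline\OO$.

Which orbits are attached to automorphic representations? For $\GL_r$, Cai \cite{Cai} showed that all of them are, by using degenerate Eisenstein series. For the other classical groups an attached orbit has to be special (\cite[Theorem 3.1]{Gin}, \cite{JLS}). We prove the converse for all split groups.

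\begin{Thm}[Theorem \ref{thm:special}]\label{thm:A}
If $G$ is split, then every special orbit of $G$ is attached to an irreducible unitary automorphic representation of $G(\A)$.
\end{Thm}

Degenerate Eisenstein series in general position only reach Richardson orbits, so one has to use residues. Let $\OO^\vee$ be a distinguished orbit of the dual group $G^\vee$, and let $\lambda$ be half of its neutral element. After normalization, the spherical Borel Eisenstein series has a nonzero square-integrable value at $\lambda$ (M{\oe}glin \cite{Moe}, Miller \cite{Mil}, Kazhdan and Okounkov \cite{KO}, Hegde \cite{Heg}). This value generates an irreducible representation $\pi(\OO^\vee)$. Its Arthur parameter is trivial on the Weil group and is given by $\OO^\vee$ on $\SL_2$. Write $d$ for Barbasch--Vogan duality.

\begin{Thm}[Theorem \ref{thm:residual}]\label{thm:B}
If $G$ is split and $\OO^\vee$ is distinguished, then $d(\OO^\vee)$ is attached to $\pi(\OO^\vee)$.
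\end{Thm}

This is the assertion of Jiang's conjecture \cite[Conjecture 4.2]{Jia} for these representations, in all types. Its vanishing half is local. It follows from \cite{BV,ABV,Mat}, and the local theory is now well developed \cite{CMO,AC,AIMV}. The nonvanishing half is global. It was known for minimal and next-to-minimal representations of simply laced groups \cite{GRS97,GMV,GGKPS2} and for $G_2$ \cite{GGJ}. Other families of Eisenstein series and residues are treated in \cite{LX} for $\GL_r$ and in \cite{JL,GS,HL} for symplectic groups. We know of no earlier result that covers a general distinguished orbit.

On $\GL_r$ every orbit is regular in a Levi subgroup, so its coefficient can be read from a constant term. This fails in other types, and it is the main difficulty. For instance, $d(\OO^\vee)$ can be the orbit $E_8(a_7)$, which meets no proper Levi subgroup. Local nonvanishing does not help by itself: a cusp form with one non-generic $p$-adic component has no Whittaker coefficient, whatever its other components are.

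We get around this with a local-global principle. For an irreducible $\pi$ and an embedding $\iota:F\to\C$, let $\OO_\iota(\pi)$ be the orbit whose closure is the associated variety of the annihilator of $\pi$ in the enveloping algebra of $\fg\otimes_\iota\C$. For a standard Levi subgroup $L$ of a split group, let $f_L$ be the sum of root vectors for the negatives of the simple roots of $L$. The \emph{$L$-semi-Whittaker coefficient} is the integral over the maximal unipotent subgroup against the character defined by $f_L$.

\begin{Thm}[Theorem \ref{thm:local-global}]\label{thm:C}
Let $\pi$ be an irreducible automorphic representation of $G(\A)$. Then $\OO_\iota(\pi)$ is attached to $\pi$ in each of the following cases.
\begin{enumerate}
\item The coefficient \eqref{eq:intro} is nonzero on $\pi$ for some $f$ which is regular in a Levi subalgebra defined over $F$, and it vanishes on $\pi$ for all larger orbits.
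\item $G$ is split, $[\fg,\fg]$ is simple, and $\pi$ has a nonzero $L$-semi-Whittaker coefficient for some $L$ with $d(G\cdot f_L)=d(\OO_\iota(\pi))$.
\end{enumerate}
\end{Thm}

Part (1) applies to every irreducible automorphic representation of $\GL_r$ or $\SL_r$. Part (2) is a substitute, in all types, for Cai's comparison of semi-Whittaker coefficients with the coefficients \eqref{eq:intro}. It produces a nonzero coefficient on $E_8(a_7)$ from one on the smaller orbit $A_4+A_3$, which is visible in a constant term.

The idea is as follows. Suppose that $f$ is maximal for $\pi$ and is centralized by a split torus. By the deformation method of Gomez, Gourevitch and Sahi \cite{GGS1,GGS2}, the coefficient of $f$ factors through the constant terms along two opposite parabolic subgroups. We carry the action of the enveloping algebra through this deformation. The coefficient then turns out to be a highest and a lowest weight vector, at the same time, for the finite $W$-algebra of $f$. (The model is the highest weight theory of \cite{BGK}, although we use none of its results.) This bounds the Gelfand--Kirillov dimension of the archimedean component.

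Section \ref{sec:orbits} proves the facts about nilpotent orbits that we need; it contains the only case-by-case argument. Section \ref{sec:eis} computes a semi-Whittaker coefficient of $\pi(\OO^\vee)$. Section \ref{sec:fourier} relates maximal Fourier coefficients to annihilators. The three theorems are proved in Section \ref{sec:main}.

\section{Results on Nilpotent Orbits}\label{sec:orbits}

We fix a nondegenerate invariant symmetric form $(\ ,\ )$ on $\fg$ over $F$. Triples $(e,h,f)$ are $\fsl_2$-triples with $[h,f]=-2f$, and $\fg^x$ is the centralizer of $x$. We call $S\in\fg(F)$ \emph{rational} if $\ad S$ is diagonalizable with eigenvalues in $\mathbb Q$. We write $\fg[S=r]$, $\fg[S>r]$ and so on for sums of its eigenspaces. We write $\OO\le\OO'$ for $\OO\subset\overline{\OO'}$. Recall that if $x\ne f$ is a nilpotent element of the Slodowy slice $f+\fg^e$, then $G\cdot f<G\cdot x$.

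\subsection{Duality}
The letter $d$ denotes the duality maps in both directions, for $G$ and for its Levi subgroups. We use the following facts (\cite[Appendix]{BV}, \cite{Spa,CM}).
\begin{enumerate}
\item[(D1)] The map $d$ reverses the order, and its image is the set of special orbits. We have $\OO\le d^2(\OO)$, with equality exactly when $\OO$ is special.
\item[(D2)] If $\OO_L$ is an orbit of a Levi subgroup $L$, then $d(G\cdot\OO_L)=\Ind_{L^\vee}^{G^\vee}d(\OO_L)$. Induction preserves codimension.
\item[(D3)] An even orbit is induced from the zero orbit of the centralizer of its neutral element, and is therefore special. Distinguished orbits are even.
\end{enumerate}
A fiber of $d$ is called a \emph{special piece}.

\begin{Lem}\label{lem:slice}
Let $(e,h,f)$ be a triple in a Levi subalgebra $\fl$, with $f$ special in $\fl$. Let $\OO\ge G\cdot f$ lie in the same special piece as $G\cdot f$. Then $(f+\fg^e)\cap\fl\cap\overline\OO=\{f\}$.
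\end{Lem}

\begin{proof}
Suppose that $x\ne f$ lies in the intersection. Then $L\cdot f<L\cdot x$, so $d(L\cdot x)\le d(L\cdot f)$. Since $G\cdot f\le G\cdot x\le\OO$, we have $d(G\cdot x)=d(G\cdot f)$. By (D2), the orbits $d(L\cdot x)$ and $d(L\cdot f)$ have the same dimension, so they are equal. Hence $L\cdot x\le d^2(L\cdot x)=L\cdot f$, a contradiction.
\end{proof}

\subsection{Rational orbits}
We need to know that certain non-special elements have isotropic centralizers, whichever rational form of the orbit they belong to.

\begin{Lem}\label{lem:parity}
Let $\fg$ be absolutely simple, let $(e,h,f)$ be a triple over $F$, and let $\fc$ be its centralizer. Suppose that over $\overline F$ the triple lies in a maximal Levi subalgebra $\fg(0)$. Let $\fg=\bigoplus\fg(k)$ be the grading by the corresponding fundamental coweight $\varpi$. Regard each $\fg(k)$ as a module for the triple, and assume the following.
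\begin{enumerate}
\item[(a)] The trivial module occurs once in $\fg(2)$, and in no other $\fg(k)$ with $k>0$.
\item[(b)] Some irreducible module occurs in $\fg(1)$ with odd multiplicity.
\item[(c)] Either $\dim\fg(2)=1$ and $\fg(k)=0$ for $k>2$, or $\fc\cap[\fg(0),\fg(0)]$ is semisimple.
\end{enumerate}
Then $\fc$ contains a nonzero nilpotent element defined over $F$.
\end{Lem}

\begin{proof}
By (a), $\fc=\fc(-2)\oplus\fc(0)\oplus\fc(2)$, and $\fc(\pm2)$ are lines. These lines generate an ideal $\fs\cong\fsl_2$, whose coroot $H$ is central in $\fc(0)$. In the first case of (c), $\fg(2)$ is the highest root space. In the second case, the center of $\fc(0)$ is spanned by $\varpi$. In both cases $H=\varpi$.

Let $K$ be the field of definition of $\fs$. Then $\fs$ is the trace zero part of a quaternion algebra $D$ over $K$. Each multiplicity space of the triple in $\fg$ is a $K$-rational representation of $\fs$. If $D$ were a division algebra, every even-dimensional irreducible representation of $\fs$ would occur in it with even multiplicity. Then $H$ would have the eigenvalue $1$ with even multiplicity, contrary to (b). So $\fs$ is split over $K$, and $\fc$ has the ideal $\mathrm{Res}_{K/F}\,\fsl_2$.
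\end{proof}

Table \ref{tab} lists eighteen orbits to which the lemma applies. In the rows with $\fg(2)=[1]$, the module $\fg(1)$ is $\mathrm{Sym}^3$, the $14$-dimensional summand of $\wedge^3$, $\wedge^3$, a half-spin module, or the $56$-dimensional module, for $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ respectively. In the other rows the modules $\fg(1),\fg(2),\dots$ are as follows.
\[
\begin{array}{ll}
\tilde A_2+A_1:\ 6\otimes2,\ 6,\ 2; & A_5+A_1:\ 15\otimes2,\ 15,\ 2;\qquad D_7:\ 64,\ 14;\\
E_6+A_1:\ 27\otimes2,\ 27,\ 2; & D_5+A_2:\ 16\otimes3,\ 10\otimes3,\ 16,\ 3.
\end{array}
\]
The Jordan types follow from the Clebsch--Gordan rule; those for the modules $27$ and $56$ can also be found in \cite{Law}. Conditions (a) and (b) can be read off. In the rows with $\dim\fg(2)>1$, the algebra $\fc\cap[\fg(0),\fg(0)]$ is zero, except that it is $\mathfrak{sp}_4$ for $A_3+2A_1$ in $E_8$ and $\fsl_2$ for $A_5+A_1$ in $E_8$. So (c) holds too.

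\begin{table}[ht]
\centering\small
\begin{tabular}{llllll}
$G$ & orbit & $\fg(0)$, and $f$ in it & $\fg(1)$ & $\fg(2)$ & $\fg(3),\fg(4)$\\ \hline
$G_2$ & $\tilde A_1$ & $\tilde A_1$ & $[4]$ & $[1]$ &\\ \hline
$F_4$ & $B_2$ & $C_3$, $(4,1^2)$ & $[5^2,4]$ & $[1]$ &\\
 & $\tilde A_2+A_1$ & $\tilde A_2+A_1$ & $[6,4,2]$ & $[5,1]$ & $[2]$\\
 & $C_3(a_1)$ & $C_3$, $(4,2)$ & $[6,4^2]$ & $[1]$ &\\ \hline
$E_6$ & $A_3+A_1$ & $A_5$, $(4,2)$ & $[6,4^3,2]$ & $[1]$ &\\
 & $A_5$ $(*)$ & $A_5$ & $[10,6,4]$ & $[1]$ &\\ \hline
$E_7$ & $(A_3+A_1)'$ & $D_6$, $(4^2,2^2)$ & $[6,4^5,2^3]$ & $[1]$ &\\
 & $A_3+2A_1$ $(*)$ & $D_6$, $(4^2,3,1)$ & $[6,5^2,4,3^2,2^3]$ & $[1]$ &\\
 & $A_5+A_1$ $(*)$ & $A_5+A_1$ & $[10,8,6,4,2]$ & $[9,5,1]$ & $[2]$\\
 & $D_6(a_2)$ & $D_6$, $(7,5)$ & $[10,8,6,4^2]$ & $[1]$ &\\ \hline
$E_8$ & $A_3+A_1$ & $E_7$, $(A_3+A_1)''$ & $[6,4^9,2^7]$ & $[1]$ &\\
 & $A_3+2A_1$ & $D_7$, $(5,2^4,1)$ & $[6,5^4,4^6,3^4,2]$ & $[5,2^4,1]$ &\\
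 & $A_5+A_1$ & $E_6+A_1$ & $[10,8,7^2,6,5^2,4,2]$ & $[9,6^2,5,1]$ & $[2]$\\
 & $E_6(a_3)+A_1$ & $E_6+A_1$ & $[10,8^2,6^3,4^2,2]$ & $[9,7,5^2,1]$ & $[2]$\\
 & $D_5(a_1)+A_2$ & $D_5+A_2$ & $[10,8^2,6^2,4^2,2]$ & $[9,7,5^2,3,1]$ & $[8,6,2],[3]$\\
 & $D_6(a_2)$ & $E_7$ & $[10,8,7^2,6,5^2,4^2]$ & $[1]$ &\\
 & $E_7(a_5)$ & $E_7$ & $[10,8^2,6^3,4^3]$ & $[1]$ &\\
 & $E_7(a_2)$ & $E_7$ & $[18,16,10,8,4]$ & $[1]$ &\\ \hline
\end{tabular}
\medskip
\caption{Jordan types of $f$ on the spaces $\fg(k)$.}\label{tab}
\end{table}

\begin{Prop}\label{prop:rational}
Let $G$ be split with $[\fg,\fg]$ simple. Let $(e,h,f)$ be a triple over $F$, and suppose that $G\cdot f$ is neither special nor minimal in its special piece. Let $L$ be the centralizer in $G$ of a maximal $F$-split torus in the centralizer of the triple. Then $f$ is special in $\fl$.
\end{Prop}

\begin{proof}
By the maximality of the torus, no nonzero nilpotent element of $\fl(F)$ centralizes the triple. Let $\fl'$ be a simple factor of $\fl$, and let $f'$ be the component of $f$ in it. The algebra $\fl'$ is split. We must show that $f'$ is special.

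In type $A$ all orbits are special. If $\fl'$ is symplectic, the multiplicity space of an odd part of the partition of $f'$ carries a nondegenerate alternating form. It would contribute a split symplectic algebra to the centralizer. So all parts are even. In the same way, all parts are odd if $\fl'$ is orthogonal. In both cases $f'$ is even, hence special.

Suppose that $\fl'$ is exceptional, so that $\fg$ is exceptional too. By the tables of the closure order (\cite{Spa}, \cite[\S13.4]{Car}), the orbits that are neither special nor minimal in their special piece are the fifteen orbits of Table \ref{tab} not marked $(*)$. Either $\fl'=[\fg,\fg]$, or $\fl'$ has type $E_6$ or $E_7$. The Bala--Carter label of $f'$ is that of $f$, except that one summand $A_1$ may be lost when $\fl$ has type $E_6+A_1$. So if $\fl'\ne[\fg,\fg]$ and $f'$ is not special, then $f'$ is $A_3+A_1$ or $A_5$ in $E_6$, or it is $(A_3+A_1)'$, $A_3+2A_1$, $A_5+A_1$ or $D_6(a_2)$ in $E_7$. Thus a non-special $f'$ appears in Table \ref{tab} in every case. This contradicts Lemma \ref{lem:parity} for $\fl'$.
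\end{proof}

\section{Residual Eisenstein Series}\label{sec:eis}

In this section $G$ is split, with Borel subgroup $B=TU$, positive roots $\Phi^+$ and Weyl group $W$. We fix the standard maximal compact subgroup $K=\prod K_v$. Let $E(g,\mu)$ be the Eisenstein series built from the spherical section $e^{\la\mu+\rho,H(g)\ra}$. Let $\xi(s)=\xi(1-s)$ be the completed Dedekind zeta function of $F$. Put
\[
k(x)=(1-x^2)\,\xi(1+x),\qquad E^*(g,\mu)=\prod_{\alpha\in\Phi^+}k(\la\mu,\alpha^\vee\ra)\cdot E(g,\mu).
\]
The only pole of $k$ is a simple pole at $0$. Its only zero at an integer is a simple zero at $1$. By the Gindikin--Karpelevich formula, the constant term of $E^*$ along $B$ is
\begin{equation}\label{eq:const}
\sum_{w\in W}\ \prod_{\alpha\in\Phi^+}k(\la w\mu,\alpha^\vee\ra)\cdot e^{\la w\mu+\rho,H(g)\ra}.
\end{equation}
This is an entire anti-invariant function of $\mu$ divided by $\prod_{\alpha>0}\la\mu,\alpha^\vee\ra$, so it is entire. Hence $E^*$ is entire \cite[IV.1.9]{MW}.

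Fix a distinguished orbit $\OO^\vee$ in $\fg^\vee$. Let $2\lambda$ be its dominant neutral element, viewed in $X^*(T)\otimes\mathbb R$. All $\la\lambda,\alpha^\vee\ra$ are integers, and $-\lambda\in W\lambda$. Let $P=LN$ be the standard parabolic subgroup such that the roots of $L$ are those with $\la\lambda,\alpha^\vee\ra=0$. Put $\theta=E^*(\cdot,\lambda)$.

\begin{Prop}\label{prop:semi}
The $L$-semi-Whittaker coefficient of $\theta$ is not identically zero, and $d(G\cdot f_L)=\OO^\vee$.
\end{Prop}

\begin{proof}
The second assertion follows from (D2) and (D3), since the dual of the regular orbit of $L$ is zero.

For the first, restrict the constant term of $E^*$ along $P$ to $L(\A)$ and divide by $\delta_P^{1/2}$. Comparison with \eqref{eq:const} shows that the result is
\[
\sum_{w\in W_L\bs W}\ \prod_{\alpha\in\Phi^+-\Phi_L}k(\la w\mu,\alpha^\vee\ra)\cdot E_L^*(l,w\mu).
\]
The Lie algebra $\fa_L$ of the split center of $L$ acts on the term $w$ through the projection of $w\mu$ to $\fa_{L,\C}^*$. The element $-\lambda$ lies in $\fa_L^*$, and all elements of $W\lambda$ have the same length. So no other element of $W\lambda$ projects to $-\lambda$. Choose a polynomial on $\fa_{L,\C}^*$ which equals $1$ at $-\lambda$ and vanishes to high order at the projections of the other elements. Apply the corresponding differential operator and let $\mu$ tend to $\lambda$. One term survives, namely
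\[
\prod_{\alpha\in\Phi^+-\Phi_L}k(-\la\lambda,\alpha^\vee\ra)\cdot E_L^*(l,-\lambda).
\]
The product is finite and nonzero, and $E_L^*(\cdot,-\lambda)$ is a twist of $E_L^*(\cdot,0)$ by a character. The differential operator commutes with taking Whittaker coefficients on $L$. So it is enough to show that $E_L^*(\cdot,0)$ is generic.

By the Casselman--Shalika formula \cite{CS}, the factors $\xi(1+\la\mu,\alpha^\vee\ra)$ cancel the unramified part of the Whittaker coefficient of $E_L$. What remains is a finite product of local Jacquet integrals, times a factor which is holomorphic and nonzero at $\mu=0$. The Jacquet functional is holomorphic and nonzero at every parameter \cite[Chapter 3]{Sha}. At $\mu=0$ the local principal series is irreducible, so the Whittaker function of its spherical vector is nonzero.
\end{proof}

Let $\pi(\OO^\vee)$ be the representation generated by $\theta$. The next statement is known \cite{Moe,Mil,KO,Heg}. To cover our normalization we include a proof, which follows the geometric approach of \cite{KO,Heg}.

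\begin{Prop}\label{prop:L2}
The form $\theta$ is square-integrable modulo the center, and $\pi(\OO^\vee)$ is irreducible.
\end{Prop}

\begin{proof}
Let $\nu\in W\lambda$. Write $\fg^\vee_j$ for the eigenspaces of $\ad\nu$, and $G^\vee_0$ for the centralizer of $\nu$, with Weyl group $W_\nu$. By \eqref{eq:const}, the part of the constant term of $\theta$ with exponent $\nu$ is the value at $x=0$ of
\[
\sum_{w\in W_\nu}A(wx)\prod_{\substack{\alpha>0\\ \la\nu,\alpha^\vee\ra=1}}\la wx,\alpha^\vee\ra\prod_{\substack{\alpha>0\\ \la\nu,\alpha^\vee\ra=0}}\la wx,\alpha^\vee\ra^{-1},
\]
with $A$ holomorphic near $0$. Let $\fn^-$ be the span of the negative root spaces of $\fg^\vee$. By the localization formula, this value is the integral over the flag variety of $G_0^\vee$ of a multiple of the Euler class of the homogeneous bundle with fiber $\fg_1^\vee/(\fg_1^\vee\cap\fn^-)$. An element of the open $G_0^\vee$-orbit in $\fg_1^\vee$ gives a section of this bundle. If $\nu$ is an exponent of $\theta$, the section must have a zero. So the open orbit contains some $e\in\fn^-$. This $e$ lies in $\OO^\vee$ and has neutral element $2\nu$.

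Let $\varpi$ be a fundamental coweight of $\fg^\vee$, and let $e_0$ be the component of $e$ of $\varpi$-weight zero. The isomorphism $(\ad e)^{2j}:\fg^\vee_{-j}\to\fg_j^\vee$ does not raise $\varpi$-weights. Hence $\tr(\varpi|\fg_j^\vee)\le\tr(\varpi|\fg^\vee_{-j})$ for $j>0$, with equality only if $(\ad e_0)^{2j}$ is an isomorphism too. Equality for $j=1$ would put $e_0$ in the open orbit. That is impossible, because $e_0$ commutes with $\varpi$ and $\OO^\vee$ is distinguished. So the Killing form of $\nu$ and $\varpi$, which is $\sum_{j>0}j\,(\tr(\varpi|\fg_j^\vee)-\tr(\varpi|\fg^\vee_{-j}))$, is negative. This is Langlands' criterion for square-integrability \cite[I.4.11]{MW}.

It follows that $\pi(\OO^\vee)$ is semisimple. It is generated by a $K$-fixed Hecke eigenvector, so it is irreducible.
\end{proof}

We quote one local result. Let $v$ be archimedean. The spherical irreducible representation of $G(F_v)$ with parameter $\lambda$ is special unipotent: its annihilator is the maximal ideal with infinitesimal character $\lambda$, and the associated variety of that ideal is the closure of $d(\OO^\vee)$. See \cite{BV} for complex $v$ and for the associated variety, and \cite[Chapters 22 and 27]{ABV} for real $v$; compare \cite[Corollary 4.6.3]{AIMV}. Thus, for every $\iota$,
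\begin{equation}\label{eq:arch}
\OO_\iota(\pi(\OO^\vee))=d(\OO^\vee).
\end{equation}

\section{Unipotent Orbits and Fourier Coefficients}\label{sec:fourier}

\subsection{Definitions}
In this section $G$ is any connected reductive group over $F$. An automorphic representation is a $(\fg_\infty,K_\infty)\times G(\A_{\rm fin})$-submodule $\pi^0$ of the space of automorphic forms. We work with the span $\pi$ of its right translates $R(g)\varphi$, $g\in G(\A)$, and we call $\pi$ irreducible if $\pi^0$ is. The elements of $\pi$ have uniform moderate growth.

Fix a nontrivial character $\psi$ of $F\bs\A$. Let $\fm$ be the Lie algebra of a unipotent $F$-subgroup $M$, and let $x\in\fg(F)$ be orthogonal to $[\fm,\fm]$. Put $\psi_x(\exp X)=\psi((x,X))$ and
\[
\FF_{\fm,x}\varphi(g)=\int\limits_{M(F)\bs M(\A)}\varphi(mg)\,\overline{\psi_x(m)}\,dm .
\]
The coefficient \eqref{eq:intro} is $\FF_{\fg[h\ge2],f}$, where $(e,h,f)$ is a triple over $F$. We say that $\pi$ \emph{supports} $f$, and its orbit, if this coefficient is nonzero on $\pi$. The choice of triple does not matter. We say that $f$ is \emph{maximal} for $\pi$ if $\pi$ supports $f$ and no larger orbit.

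The form $\omega(X,Y)=(f,[X,Y])$ is symplectic on $\fg[h=1]$. Let $\fm$ be the sum of $\fg[h\ge2]$ and a Lagrangian subspace of $\fg[h=1]$. Fourier expansion along $M$ writes $\FF_{\fg[h\ge2],f}$ as a sum of left translates of $\FF_{\fm,f}$. So $\pi$ supports $f$ if and only if $\FF_{\fm,f}$ is nonzero on $\pi$.

\subsection{Deformation}
The method and the results of this subsection are due to Gomez, Gourevitch and Sahi \cite{GGS1,GGS2}; see also \cite{GGKPS1}. We give proofs because we need the individual steps.

Fix a triple $(e,h,f)$ over $F$ and a rational $Z$ commuting with it. Fix a Lagrangian $F$-subspace $\mathfrak i$ of $\fg[h=1,Z=0]$. For rational $t\ge0$ put $S_t=h+tZ$ and
\[
\fp_t=\fg[S_t=1,Z<0],\qquad \fa_t=\fg^f\cap\fg[S_t=1],\qquad \fq_t=[e,\fg]\cap\fg[S_t=1,Z>0].
\]
The space $\fa_t$ is the radical of $\omega$ on $\fg[S_t=1]$. Since $\fg^f\subset\fg[h\le0]$, we have $\fa_0=0$ and $\fg[S_t=1,Z>0]=\fa_t\oplus\fq_t$. So $\omega$ pairs $\fp_t$ and $\fq_t$ perfectly. Define
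\[
\fm_t^-=\fg[S_t>1]\oplus\mathfrak i\oplus\fp_t,\qquad \fm_t^0=\fm_t^-\oplus\fa_t,\qquad \fm_t^+=\fg[S_t>1]\oplus\mathfrak i\oplus\fa_t\oplus\fq_t .
\]
These are $\omega$-isotropic subalgebras. Call $t$ \emph{critical} if $\fg[S_t=1,Z\ne0]\neq0$. There are finitely many critical values, and the three algebras coincide at the other values. If $t<t'$ and no critical value lies strictly between them, then $\fm_t^+=\fm_{t'}^-$. For large $t$, all three contain $\fg[Z>0]$.

Call $y$ \emph{$t$-admissible} if $y\in\fg^e(F)\cap\fg[Z<0,\,S_t>-2]$. Then $f+y$ defines a character of each $\fm_t^\bullet$, and we write $\FF_t^\bullet(y)$ for $\FF_{\fm_t^\bullet,f+y}$.

\begin{Lem}\label{lem:step}
Let $y$ be $t$-admissible.
\begin{enumerate}
\item $\FF_t^-(y)=\sum_{y'}\FF_t^0(y+y')$, where $y'$ runs over $\fg^e(F)\cap\fg[S_t=-1]$.
\item For $\varphi\in\pi$ we have the absolutely convergent formula
\[
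\FF_t^+(y)\var\varphi(g)=\int_{\fq_t(\A)}\FF_t^0(y)\varphi(\exp(q)g)\,dq .
\]
Moreover, $\FF_t^+(y)$ vanishes on $\pi$ if and only if $\FF_t^0(y)$ does.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (1) is the Fourier expansion along $\fa_t$, which is dual to $\fg^e\cap\fg[S_t=-1]$. Note that each $y'$ lies in $\fg[Z<0]$.

Part (2) is root exchange. The element $f+y$ is orthogonal to $\fp_t$ and $\fq_t$. For $p\in\fp_t(\A)$ and $q\in\fq_t(\A)$ this gives
\begin{equation}\label{eq:heis}
\FF_t^0(y)\varphi(\exp(q)\exp(p))=\psi(\omega(q,p))\,\FF_t^0(y)\varphi(\exp(q)).
\end{equation}
Together with smoothness and uniform moderate growth, \eqref{eq:heis} shows that $q\mapsto\FF_t^0(y)\varphi(\exp q)$ is a Schwartz--Bruhat function. Now expand the coefficient along $\fm_t^0\cap\fm_t^+$ in a Fourier series along $\fp_t$. The terms are the left translates of $\FF_t^0(y)$ by $\exp\fq_t(F)$. Integration over $\fq_t(F)\bs\fq_t(\A)$ gives the formula. If $\FF_t^+(y)$ vanishes on $\pi$, apply it to $R(\exp p)\varphi$. By \eqref{eq:heis}, the Fourier transform of our Schwartz--Bruhat function is zero, so $\FF_t^0(y)$ vanishes on $\pi$.
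\end{proof}

Let $S$ be rational and $f\in\fg[S=-2](F)$. By the graded Jacobson--Morozov theorem, there is a triple $(e,h,f)$ over $F$ such that $Z=S-h$ is rational and commutes with the triple. We use this triple and this $Z$ when $S$ and $f$ are given.

\begin{Lem}\label{lem:down}
Let $S$ be rational, $f\in\fg[S=-2](F)$ and $y\in\fg[S>-2](F)$. If $\FF_{\fg[S>1],f+y}$ is nonzero on $\pi$, then $\pi$ supports $f$.
\end{Lem}

\begin{proof}
We have $S=S_1$. By Fourier expansion, we may change $y$ by an element of $\fg[S=-1](F)$ and assume that $\FF_{\fm_1^-,f+y}$ is nonzero on $\pi$. The group $\exp\fg[S>0](F)$ normalizes $\fm_1^-$. Since $\fg=[f,\fg]\oplus\fg^e$, we can conjugate by this group, one $S$-weight at a time, to arrange that $y\in\fg^e$. The part of $y$ in $\fg[Z\ge0]$ lies in $\fg[S\ge0]$, so it is orthogonal to $\fm_1^-$ and we discard it. Now $y$ is $t$-admissible for $0\le t\le1$.

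By Lemma \ref{lem:step}, if $\FF_t^+(y)$ is nonzero on $\pi$ then so is $\FF_t^-(y)$. Letting $t$ decrease, we find that $\FF_0^+(y)$ is nonzero on $\pi$. Since $y\in\fg[h\ge0]$, this coefficient equals $\FF_0^+(0)$.
\end{proof}

\begin{Lem}\label{lem:max}
Suppose that $f$ is maximal for $\pi$. Then $\FF_t^-(0)=\FF_t^0(0)$ on $\pi$ for all $t$. If $S$ is rational and $f\in\fg[S=-2]$, then $\FF_{\fg[S>1],f}$ is nonzero on $\pi$.
\end{Lem}

\begin{proof}
Suppose that $\FF_t^0(y)$ is nonzero on $\pi$ for some nonzero $y\in\fg^e(F)\cap\fg[S_t=-1]$. Let $t$ increase. The $S_t$-weights of $y$ decrease strictly. As long as $y$ is admissible, Lemma \ref{lem:step} carries the nonvanishing across each critical value. This may add to $y$ a term of weight $-1$, which does not cancel the terms already present.

Thus we reach a first value $t^*$ at which $y$ has a component $y_0\ne0$ of weight $-2$. The coefficient $\FF_{\fm_{t^*}^-,f+y}$ is nonzero on $\pi$, and hence so is $\FF_{\fg[S_{t^*}>1],f+y}$. By Lemma \ref{lem:down}, $\pi$ supports $f+y_0$. This element lies in the Slodowy slice, so its orbit is larger than that of $f$. This contradicts maximality. The first assertion now follows from Lemma \ref{lem:step} (1).

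By the first assertion and Lemma \ref{lem:step} (2), the nonvanishing of $\FF_0^+(0)$ passes to $\FF_1^-(0)$. The latter contains $\FF_{\fg[S>1],f}$ as an inner integral.
\end{proof}

\subsection{Connection to annihilators}
Fix $\iota:F\to\C$, and extend it to $\overline F$. A subscript $\iota$ denotes extension of scalars. The enveloping algebra $\UU$ of $\fg_\iota$ acts on $\pi$. Let $J$ be the annihilator and $\mathcal V(J)\subset\fg_\iota$ its associated variety. If $\pi$ is irreducible, then $\mathcal V(J)$ is the closure of one nilpotent orbit \cite{Jos}, which is $\OO_\iota(\pi)$. There is a constant $c\neq0$ such that the derivative of $\psi_f$ along $Y\in\fm_\iota$ is $c(f,Y)$.

Let $\fm$ be one of the algebras $\fm_t^\bullet$. For $u\in\UU$ define a functional on $\pi$ by
\[
\ell_u(\varphi)=\FF_{\fm,f}(u\varphi)(1).
\]
We say that $u$ is \emph{$\fm$-Whittaker} if $\ell_u\ne0$ and $\ell_u(Y\varphi)=c(f,Y)\ell_u(\varphi)$ for all $Y\in\fm_\iota$ and $\varphi\in\pi$. In this case $\ell_u$ is $(M(\A),\psi_f)$-equivariant. Indeed, $u$ commutes with $M(\A_{\rm fin})$ and with the factors of $\fm_\infty\otimes\C$ other than $\fm_\iota$, and $M(F_\infty)$ is connected.

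The next proposition is the key step.

\begin{Prop}\label{prop:weights}
Suppose that $f$ is maximal for $\pi$. If $u\in\UU$ is an eigenvector of $\ad Z$ and is $\fm_0^-$-Whittaker, then its weight is zero.
\end{Prop}

\begin{proof}
We show that no $\fm_t^\bullet$ has a Whittaker element of positive weight. This suffices, because $\fm_0^-$ becomes $\fm_0^+$ when $Z$ is replaced by $-Z$.

For large $t$ the claim is clear. By the Poincar\'e--Birkhoff--Witt theorem, an element $u$ of positive weight lies in $\fg[Z>0]_\iota\,\UU$. Since $\fg[Z>0]\subset\fm_t^\bullet$ and $f$ is orthogonal to $\fg[Z>0]$, we get $\ell_u=0$. As $\fm_t^+=\fm_{t'}^-$ for consecutive critical values, it remains to prove the following two statements.

\emph{Step 1. If $u$ is $\fm_t^-$-Whittaker of weight $k$, then there is an $\fm_t^0$-Whittaker element of weight at least $k$.}
By Lemma \ref{lem:max}, the two algebras give the same functional $\ell_u$, and $\FF_t^0(0)(Y\varphi)(1)=0$ for $Y\in\fa_{t,\iota}$. Therefore
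\[
\ell_{[u,Y]}(\varphi)=\ell_u(Y\varphi)\qquad(Y\in\fa_{t,\iota}).
\]
This functional is again equivariant under $\fm^-_{t,\iota}$, because $[\fa_t,\fm_t^-]$ lies in $\fm_t^-$ and is orthogonal to $f$. If it is nonzero for some homogeneous $Y$, replace $u$ by $[u,Y]$. This raises the weight and does not raise the degree, so the process stops. When it stops, $u$ is $\fm_t^0$-Whittaker.

\emph{Step 2. If $u$ is $\fm_t^0$-Whittaker of weight $k$, then there is an $\fm_t^+$-Whittaker element of weight $k$.}
Write $\FF=\FF_t^0(0)$, and let $\ell=\ell_u$ be the functional formed with $\fm_t^0$. For $q\in\fq_t(\A)$, let $q_\iota$ be its image in $\fq_{t,\iota}$. Then
\[
\ell(R(\exp q)\varphi)=\FF\big((\Ad(\exp(-q_\iota))u)\,\varphi\big)(\exp q).
\]
The functions $q\mapsto\omega(q_\iota,Y)$, with $Y\in\fp_{t,\iota}$, are the linear coordinates on $\fq_{t,\iota}$. So $\Ad(\exp(-q_\iota))u$ is a finite sum of terms
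\[
\omega(q_\iota,Y_1)\cdots\omega(q_\iota,Y_n)\,u_1,
\]
where the $Y_j\in\fp_{t,\iota}$ and $u_1\in\UU$ are homogeneous, and their weights add up to $k$. Differentiating \eqref{eq:heis} gives
\[
\FF(Y\varphi)(\exp q)=c\,\omega(q_\iota,Y)\,\FF\varphi(\exp q)\qquad(Y\in\fp_{t,\iota}).
\]
Let $u'$ be the sum of the corresponding elements $c^{-n}Y_1\cdots Y_nu_1$. It has weight $k$, and
\[
\ell(R(\exp q)\varphi)=\FF(u'\varphi)(\exp q).
\]
By Lemma \ref{lem:step} (2), this is a Schwartz--Bruhat function of $q$, and
\[
\ell'(\varphi):=\int_{\fq_t(\A)}\ell(R(\exp q)\varphi)\,dq=\FF_t^+(0)(u'\varphi)(1).
\]
The functional $\ell$ is equivariant under $\exp(\fm_t^0\cap\fm_t^+)(\A)$. The integral is taken over the quotient of $\exp\fm_t^+(\A)$ by this subgroup, so $\ell'$ is equivariant under $\exp\fm_t^+(\A)$. Finally, for $p\in\fp_t(\A)$,
\[
\ell'(R(\exp p)\varphi)=\int_{\fq_t(\A)}\ell(R(\exp q)\varphi)\,\psi(\omega(q,p))\,dq .
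\]
Since $\ell\neq0$, Fourier inversion gives $\ell'\ne0$. So $u'$ is $\fm_t^+$-Whittaker.
\end{proof}

Part (1) of the next result is Matumoto's theorem \cite{Mat}. It comes out of the proof of part (2).

\begin{Prop}\label{prop:ann}\
\begin{enumerate}
\item If $\pi$ supports $f$, then $f\in\mathcal V(J)$.
\item Suppose that $\pi$ is irreducible and $f$ is maximal for $\pi$. Let $\fl$ be the centralizer of a rational $Z$ commuting with $(e,h,f)$. If
\[
(f+\fg^e)_\iota\cap\fl_\iota\cap\mathcal V(J)=\{f\},
\]
then $\OO_\iota(\pi)=G\cdot f$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\fm=\fm_0^-$, with $Z=0$ in part (1). We work over $\C$ and drop the subscript $\iota$. Put $\fm'=\{Y-c(f,Y):Y\in\fm\}$ and $Q=\UU/\fm'\UU$. Give $\UU$ the Kazhdan filtration, in which $\fg[h=j]$ has degree $2-j$. The finite $W$-algebra is $\mathcal W=Q^{\ad\fm}$. We use the following results of Premet \cite{Pre} and Gan and Ginzburg \cite{GG}, in their right-handed form.
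\begin{enumerate}
\item[(i)] $\gr Q=\C[cf+\fm^\perp]$, and this algebra is generated in positive degrees.
\item[(ii)] The adjoint action gives an isomorphism $M\times(cf+\fg^e)\to cf+\fm^\perp$.
\item[(iii)] $\gr\mathcal W=\C[cf+\fm^\perp]^M=\C[cf+\fg^e]$.
\end{enumerate}
All of this is compatible with the grading by $\ad Z$.

The set $I=\{u\in\UU:\ell_u=0\}$ is a proper right ideal containing $\fm'\UU$ and $J$. Let $V=\UU/I$, and let $\Sigma\subset cf+\fm^\perp$ be the support of $\gr V$. Since $\gr V$ is a nonzero graded quotient of $\gr Q$, we have $cf\in\Sigma$. The ideal $J$ is stable under $\ad h$, and the Kazhdan symbol of an $\ad h$-eigenvector is its ordinary symbol. Hence $\Sigma\subset\mathcal V(J)$. As $\mathcal V(J)$ is a cone, this proves (1).

Now let $w\in\mathcal W$ have nonzero $Z$-weight, and lift it to $u\in\UU$ of the same weight. Then $u\fm'\subset\fm'\UU$, so $\ell_u$ is $\fm$-equivariant. Proposition \ref{prop:weights} gives $u\in I$. By (iii), every $M$-invariant function of nonzero $Z$-weight therefore vanishes on $\Sigma$. By (ii), a point of $\Sigma$ is $M$-conjugate to a point $x\in cf+\fg^e$, and we have just shown that $x\in\fl$. Also $x\in\mathcal V(J)$. The hypothesis gives $x=cf$. So
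\[
\dim\Sigma\le\dim\fm=\tfrac12\dim G\cdot f .
\]
Elements of ordinary degree at most $n$ have Kazhdan degree $O(n)$. So the Gelfand--Kirillov dimension of $V$ is at most $\frac12\dim G\cdot f$.

Let $J_0$ be the annihilator of the right module $V$. It is a two-sided ideal with $J\subset J_0\subset I$. The inequality of Gabber and Joseph \cite[Theorem 9.11]{KL} says that the Gelfand--Kirillov dimension of $\UU/J_0$ is at most twice that of $V$. Thus $\dim\mathcal V(J_0)\le\dim G\cdot f$.

The subspace $J_0\pi^0$ is a submodule of $\pi^0$. If it were all of $\pi^0$, then $\pi=J_0\pi$ would be killed by $\ell_1$, which is false. So $J_0\pi^0=0$ and $J_0=J$. Hence $\dim\OO_\iota(\pi)\le\dim G\cdot f$, while $G\cdot f\le\OO_\iota(\pi)$ by (1).
\end{proof}

\section{Main Results}\label{sec:main}

\subsection{The local-global principle}

\begin{Thm}\label{thm:local-global}
Let $\pi$ be an irreducible automorphic representation of $G(\A)$, and let $\iota:F\to\C$. Then $\OO_\iota(\pi)$ is attached to $\pi$ in each of the following cases.
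\begin{enumerate}
\item Some $f$ which is maximal for $\pi$ is regular in a Levi subalgebra defined over $F$.
\item $G$ is split, $[\fg,\fg]$ is simple, and $\pi$ has a nonzero $L$-semi-Whittaker coefficient for some standard Levi subgroup $L$ with $d(G\cdot f_L)=d(\OO_\iota(\pi))$.
\end{enumerate}
\end{Thm}

\begin{proof}
Put $\OO=\OO_\iota(\pi)$. By Proposition \ref{prop:ann} (1), every orbit supported by $\pi$ is at most $\OO$. So we need only show that $\pi$ supports $\OO$.

(1) Take the triple in the given Levi subalgebra $\fl$. (A Levi subalgebra over $F$ means a Levi factor of a parabolic subalgebra over $F$, so $\fl$ is the centralizer of a rational $Z$.) Since $f$ is regular in $\fl$, it is the only nilpotent element of $(f+\fg^e)\cap\fl$. Proposition \ref{prop:ann} (2) gives $\OO=G\cdot f$.

(2) The semi-Whittaker coefficient is $\FF_{\fg[S>1],f_L}$, where $S$ is the sum of the positive coroots. By Lemma \ref{lem:down}, $\pi$ supports $f_L$. If $f_L$ is maximal for $\pi$, we are done by (1). Otherwise there is an $f$, maximal for $\pi$, with
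\[
G\cdot f_L<G\cdot f\le\OO .
\]
The outer orbits have the same dual, so all three lie in one special piece. If $f$ is special, then $\OO\le d^2(\OO)=G\cdot f$ and we are done. If not, Proposition \ref{prop:rational} applies. It gives a rational $Z$, commuting with a triple through $f$, such that $f$ is special in the centralizer of $Z$. Lemma \ref{lem:slice} verifies the hypothesis of Proposition \ref{prop:ann} (2). Hence $\OO=G\cdot f$.
\end{proof}

Every nilpotent element of $\mathfrak{gl}_r(F)$ or $\fsl_r(F)$ is regular in a Levi subalgebra over $F$. So every irreducible automorphic representation of $\GL_r(\A)$ or $\SL_r(\A)$ has an attached orbit, and each archimedean component determines it.

\subsection{Residual representations}

\begin{Thm}\label{thm:residual}
Let $G$ be split and let $\OO^\vee$ be distinguished. Then $d(\OO^\vee)$ is attached to $\pi(\OO^\vee)$.
\end{Thm}

\begin{proof}
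Suppose first that $[\fg,\fg]$ is simple. The orbit $\OO^\vee$ is special by (D3). So \eqref{eq:arch} and Proposition \ref{prop:semi} give
\[
d\big(\OO_\iota(\pi(\OO^\vee))\big)=d^2(\OO^\vee)=\OO^\vee=d(G\cdot f_L).
\]
By Propositions \ref{prop:semi} and \ref{prop:L2}, Theorem \ref{thm:local-global} (2) applies.

In general, the vanishing follows from \eqref{eq:arch} and Proposition \ref{prop:ann} (1). For the nonvanishing, pull $\theta$ back to the simply connected cover of the derived group. This does not change unipotent subgroups. The pullback is the product of the forms $\theta$ of the simple factors, so the first case applies to each factor.
\end{proof}

\begin{Ex}
Let $G=E_8$. The eleven distinguished orbits and the orbits attached to their residual representations are as follows.
\[
\begin{array}{c|cccccc}
\OO^\vee & E_8 & E_8(a_1) & E_8(a_2) & E_8(a_3) & E_8(a_4) & E_8(b_4)\\ \hline
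d(\OO^\vee) & 0 & A_1 & 2A_1 & A_2 & A_2+A_1 & A_2+2A_1
\end{array}
\]
\[
\begin{array}{c|ccccc}
\OO^\vee & E_8(a_5) & E_8(b_5) & E_8(a_6) & E_8(b_6) & E_8(a_7)\\ \hline
d(\OO^\vee) & 2A_2 & D_4(a_1) & D_4(a_1)+A_1 & D_4(a_1)+A_2 & E_8(a_7)
\end{array}
\]
In the last case $L$ has type $A_4+A_3$, and five non-special orbits lie strictly between $A_4+A_3$ and $E_8(a_7)$. The proof shows that none of these six orbits can be maximal.
\end{Ex}

\subsection{All special orbits}
Let $\OO^\vee$ be any orbit of $\fg^\vee$. It meets some standard Levi subalgebra in a distinguished orbit $\OO_L^\vee$. Let $P=LN$ now denote the corresponding parabolic subgroup of $G$, and let $N^-$ be opposite to $N$. Put $\tau=\pi(\OO_L^\vee)$. For $K$-finite $\phi\in\Ind_{P(\A)}^{G(\A)}\tau$, let $E(\phi,\nu)$ be the Eisenstein series. It is holomorphic on the unitary axis $i(\fa_L^G)^*$.

\begin{Thm}\label{thm:special}
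Let $G$ be split. For $\nu\in i(\fa_L^G)^*$ outside a proper real-analytic subset, the space of the forms $E(\phi,\nu)$ has an irreducible unitary summand to which $d(\OO^\vee)$ is attached. In particular, every special orbit of $G$ is attached to an irreducible unitary automorphic representation.
\end{Thm}

\begin{proof}
The last assertion follows from the first by (D1). Put $\OO_L=d(\OO_L^\vee)$ and $\OO=d(\OO^\vee)$, so that $\OO=\Ind_L^G\OO_L$ by (D2). We may assume that $L\ne G$.

For unitary $\nu$, the space of the $E(\phi,\nu)$ is a quotient of an admissible unitary representation, so it is a direct sum of irreducible unitary ones. The associated variety of the annihilator of an induced representation is the closure of the induced orbit (see \cite[\S4]{BB}). By \eqref{eq:arch} and Proposition \ref{prop:ann} (1), every summand supports only orbits in $\overline\OO$. It remains to find $f\in\OO$ and $\phi$ such that the meromorphic function
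\begin{equation}\label{eq:mero}
\nu\longmapsto\FF_{\fg[h\ge2],f}E(\phi,\nu)(1)
\end{equation}
is not identically zero. We do this by the usual method of isolating one double coset.

\emph{Choice of $f$.} By Theorem \ref{thm:residual}, some $f_1\in\OO_L$ is maximal for $\tau$. Let $\fn$ be the Lie algebra of $N$, and choose an $F$-point $f$ of the dense open subset $(f_1+\fn)\cap\OO$ of $f_1+\fn$. The map $G\times^P(\overline{\OO_L}+\fn)\to\overline\OO$ has a finite fiber over $f$. The cocharacter $h$ of a triple through $f$ acts on this fiber, so it fixes the base point and lies in $P$. After conjugating by $N(F)$, we may assume that $h\in\fl$. Then $f_1\in\fl[h=-2]$.

Let $M=\exp\fg[h\ge2]$ and $M^-=M\cap N^-$. Then $M=(M\cap N)(M\cap L)M^-$. The character $\psi_f$ is trivial on $M\cap N$ and equals $\psi_{f_1}$ on $M\cap L$. By Lemma \ref{lem:max}, $\FF_{\fl[h>1],f_1}$ is nonzero on $\tau$. Choose a factorizable $(K\cap L(\A))$-finite vector $\tau_0$ whose coefficient is nonzero at $1$.

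\emph{Choice of $\phi$.} Let $H_P:G(\A)\to\fa_L^G$ be the usual map. Fix a compact set $\Omega\subset M(\A)$ with $M(F)\Omega=M(\A)$. Only finitely many $\gamma\in P(F)\bs G(F)$ have $\|H_P(\gamma m)\|\le1$ for some $m\in\Omega$. Let $\Gamma$ be the set of those that do not lie in $P(F)M(F)$. Fix a finite place $v_0$. The $M$-orbit of the base point of $P\bs G$ is $F$-isomorphic to $M^-$. Hence, for $\gamma\in\Gamma$, the image of $\gamma\Omega$ in $P(F_{v_0})\bs G(F_{v_0})$ is a compact set which misses the base point.

Let $S_0$ be a finite set of finite places containing $v_0$. Take it so large that, at the other finite places $v$, the vector $\tau_0$ is spherical and $\psi_f$ is trivial on $M^-(F_v)\cap K_v$. Define $\phi=\otimes\phi_v$, with $\phi(1)=\tau_0$, as follows. For finite $v\notin S_0$, let $\phi_v$ be spherical. For $v\in S_0$, let $\phi_v$ be supported on $P(F_v)N_v'$ and constant on $N_v'$. Here $N'_v\subset N^-(F_v)\cap K_v$ is a compact open subgroup. We take it so small that $\psi_f$ is trivial on $M^-(F_v)\cap N_v'$, and that $\phi_{v_0}$ vanishes on $\gamma\Omega$ for all $\gamma\in\Gamma$. At the archimedean places, take any $K_v$-finite section with the required value at $1$.

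\emph{Nonvanishing.} Let $b\ge0$ be a smooth function on $\fa_L^G$, supported in the unit ball, with $b(0)>0$. The pseudo-Eisenstein series
\[
\Theta(g)=\sum_{\gamma\in P(F)\bs G(F)}b(H_P(\gamma g))\,\phi(\gamma g)
\]
is an integral of the $E(\phi,\nu)$ over a translate of the unitary axis in the domain of convergence. So it is enough to show that the coefficient of $\Theta$ at $1$ is nonzero. On $\Omega$, only the terms with $\gamma\in P(F)M(F)$ contribute. Unfolding them gives
\[
\FF_{\fg[h\ge2],f}\Theta(1)=\int_{M^-(\A)}b(H_P(m))\;\FF_{\fl[h>1],f_1}\phi(m)\;\overline{\psi_f(m)}\,dm .
\]
For $m\in N^-(\A)$, each local term of $\la\rho_P,H_P(m)\ra$ is at most $0$. At a finite place it is $0$ if $m_v\in K_v$, and otherwise it is bounded away from $0$, uniformly in $v$. At an archimedean place it tends to $0$ only when $m_v$ tends to $1$. So if the support of $b$ is small, the integrand vanishes unless $m_\infty$ is close to $1$ and $m_{\rm fin}$ lies in a fixed compact open subgroup, on which the integrand is constant. There $\FF_{\fl[h>1],f_1}\phi(m)\overline{\psi_f(m)}$ is close to its nonzero value at $1$. Hence the integral is nonzero, and \eqref{eq:mero} is not identically zero.
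\end{proof}

\begin{Rem}
Together with \cite{JLS}, Theorem \ref{thm:special} shows that an orbit of a split symplectic or special orthogonal group is attached to some irreducible automorphic representation if and only if it is special. Our method does not tell which rational forms of the orbit carry a nonzero coefficient. When $\OO^\vee$ is not distinguished, it also does not decide whether a given point, such as $\nu=0$, lies in the exceptional set.
\end{Rem}

\end{document}
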